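\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}

\newtheorem{thm}{Theorem}
\newtheorem*{main*}{Main Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{exa}[thm]{Example}

\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\lcm}{lcm}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Fp}{\mathbb F_p}

\title{Primitive points on elliptic curves with complex multiplication}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $E$ be an elliptic curve over $\Q$ with complex multiplication and let $P$ be a rational point of infinite order. The primitive point conjecture of Lang and Trotter predicts how often $P$ generates $E(\Fp)$. Without assuming the Riemann hypothesis, we prove that for a positive proportion of the primes $p$ the index of $\langle P\rangle$ in $E(\Fp)$ divides an explicit integer $e\leq 326$. We also obtain index one. For instance, the point $(-1,1)$ on $Y^2=X^3-2X$ is primitive for a positive proportion of the primes. If $j(E)\neq 1728,8000$, then almost every rational point on the quadratic twists of $E$ is primitive for infinitely many primes. The proofs use a recent zero-free half-plane for Dedekind zeta functions and a recent bilinear estimate.
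\end{abstract}

\section{Introduction}

Let $E$ be an elliptic curve over $\Q$ and let $P\in E(\Q)$ have infinite order. For a prime $p$ of good reduction, write $i_p(P)$ for the index in $E(\Fp)$ of the subgroup generated by $(P \bmod p)$. The point $P$ is \emph{primitive} for $p$ if $i_p(P)=1$. In 1977 Lang and Trotter \cite{LT} conjectured that the primes for which $P$ is primitive have a density, and gave a formula for it. This is the elliptic analogue of Artin's conjecture on primitive roots. The density can vanish for local reasons, for example when $E[2]$ is rational; see \cite{JPS}. The basic questions are the following:

\begin{description}
\item[(PP)] In the absence of a local obstruction, is $P$ primitive for infinitely many primes?
\item[(BI)] Is $i_p(P)$ at least bounded on an infinite set of primes?
\end{description}

For curves with complex multiplication, Gupta and Murty \cite{GM} obtained an asymptotic formula at the split primes, assuming the generalized Riemann hypothesis. Their unconditional result requires a group of rational points of rank at least $6$. For a single point, a height argument shows that the order of $(P\bmod p)$ exceeds $p^{1/3-\varepsilon}$ for almost all $p$ (\cite{Matthews}). To our knowledge, neither question had been answered unconditionally for any specified point on an elliptic curve over $\Q$.

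We answer (BI) for every point on every curve with complex multiplication, with a number of primes of the conjectured order of magnitude. Densities are relative to the set of all primes.

\begin{main*}
Let $E$ be an elliptic curve over $\Q$ with complex multiplication by an order in the imaginary quadratic field $K$ of discriminant $D_K$. Put $e=\lcm(2,|D_K|)$. Let $P_1,\ldots,P_n\in E(\Q)$ have infinite order. Then the primes $p$ such that each of $i_p(P_1),\ldots,i_p(P_n)$ divides $e$ have positive lower density.
\end{main*}

Since $|D_K|\leq 163$, every point of infinite order has order greater than $p/326$ modulo a positive proportion of the primes $p$. (The primes we construct satisfy $\#E(\Fp)=p+1$.) Concerning (PP), we first treat explicit points:

\begin{thm}\label{explicit}
Let $E$ be the curve $Y^2=X^3+DX$, with $D$ a non-zero integer, and let $P=(u,v)\in E(\Q)$ have infinite order. Suppose that $D$ and $u$ belong to the group generated by $-1$, $2$, $3$ and the non-zero rational squares. Suppose that for $a=7$ or for $a=19$ the number $D$ is a square and $u$ is a non-square modulo the large primes $p\equiv a \pmod{24}$. Then $P$ is primitive for a set of primes of positive lower density. This applies to the point $(-1,1)$ on $Y^2=X^3-2X$.
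\end{thm}

Next, write $E$ as $Y^2=f(X)$ with $f\in\Z[X]$ a monic cubic. For $t\in\Q$ with $f(t)\neq 0$, let $E_t$ be the curve $f(t)Y^2=f(X)$ and let $P_t=(t,1)$. Up to isomorphism, every rational point of infinite order on a quadratic twist of $E$ is some $P_t$.

\begin{thm}\label{generic}
Suppose that $E$ has complex multiplication and that $j(E)\neq 8000$. If $j(E)=1728$, suppose that $f=X^3+DX$ where $D>0$ or $v_2(D)$ is odd. Then, for all but $O_f(H)$ of the $\asymp H^2$ rational numbers $t$ of height at most $H$, the point $P_t$ is primitive on $E_t$ for a set of primes of positive upper density.
\end{thm}

These results fall short of the full conjecture. We do not prove that the density exists, we do not decide (PP) for every given point, and we say nothing about curves without complex multiplication.
\newline

We rely on two analytic theorems from preprints of 2026, which we state in section~\ref{prelim} and do not reprove. One is Liu's zero-free half-plane for all Dedekind zeta functions \cite{Liu}, which extends results of OpenAI \cite{OQRH,OArtin}. The other is a bilinear estimate of OpenAI \cite{OPD}, as extended to arbitrary shifts by Hu, L\"u, Wang and Wu \cite{HLWW}.

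The plan follows the proof in \cite{OArtin} that every admissible integer is a primitive root for infinitely many primes, which builds on Hooley \cite{Hooley}. One finds primes for which the group order has one very large prime factor. That factor is excluded from the index by heights, and the other factors by Kummer theory. As in the unconditional part of \cite{GM}, we use supersingular primes, so the group order is $p+1$.

We need an asymptotic count of such primes, with the small prime factors of $p+1$ prescribed. We prove it in section~\ref{shifted}. The averaging of weights and the replacement of primes by sifted integers used there come from \cite{OPD}, where the resulting sums are evaluated by a second correlation estimate. We evaluate them by a short recursion for their moments, in the spirit of Bombieri's asymptotic sieve \cite{Bombieri}. Theorem~\ref{generic} comes from showing that many independent points cannot all fail, an idea familiar from \cite{HB}.

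\section{Preliminaries}\label{prelim}

The letters $p,q,\ell,Q$ denote primes and $\tau$ is the divisor function. The \emph{$y$-part} of a positive integer is its largest divisor with no prime factor greater than $y$. The real parameter $x$ tends to infinity, and
$$L=\log x,\qquad W=\exp(L^{0.24}),\qquad V(z)=\prod_{\ell\leq z}\Bigl(1-\frac1\ell\Bigr).$$
A positive integer is \emph{$z$-rough} if it has no prime factor $\leq z$, and \emph{rough} if it is $W$-rough. We put
$$\vartheta(m)=\mathbf 1_{m\text{ prime}}\log m,\qquad r(m)=\frac{\mathbf 1_{m\text{ rough}}}{V(W)}.$$

\begin{thm}[{\cite[Theorem 17.1]{Liu}}]\label{zerofree}
There is an absolute constant $B$, with $1/2\leq B<1$, such that no Dedekind zeta function of a number field has a zero of real part greater than $B$.
\end{thm}

We fix for the whole paper
$$\delta=\frac{1-B}{8}\leq\frac1{16},\qquad c=\log\frac1{1-\delta}>0.$$

For $0.1<a<0.2$ let $\mathcal P_a$ be the set of primes in $[\exp(L^a),\exp(2L^a)]$. Put $V_a=\sum_{\ell\in\mathcal P_a}1/\ell$, which tends to $\log 2$, and let $\omega_a(h)$ be the number of primes of $\mathcal P_a$ dividing $h$. For a finite set $\mathcal A\subset(0.1,0.2)$ define
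$$\mathcal W_{\mathcal A}(h)=\prod_{a\in\mathcal A}\frac{2^{1-\omega_a(h)}\,\omega_a(h)}{V_a}.$$
This weight is bounded in terms of $\#\mathcal A$.

\begin{thm}[{\cite[Theorem 3.1]{OPD}, \cite[Lemma 4.1]{HLWW}}]\label{typeII}
Fix $\eta,C,A>0$, and fix a finite set $\mathcal A\subset(0.1,0.2)$ whose cardinality is large enough in terms of $\eta,C,A$ only. Let $H_1,H_2\geq x^\eta$ with $H_1H_2\asymp x$. Let $F$ satisfy $|F|\leq1$ and $F(\ell h)=F(h)$ for all $h\geq1$ and all $\ell\in\bigcup_{a\in\mathcal A}\mathcal P_a$. Let $I\subseteq[H_1,2H_1]$ be an interval. Let $\beta_n$ be supported on the rough integers in $[H_2,2H_2]$, with $|\beta_n|\leq L^C$. Then
$$\sum_{m\in I}\sum_n\frac{\vartheta(m)-r(m)}{\log m}\,\beta_n\,F(mn+1)\,\mathcal W_{\mathcal A}(mn+1)\ll xL^{-A},$$
where the implied constant depends only on the fixed data.
\end{thm}

The statement in \cite{OPD} has $mn-1$ in place of $mn+1$, and \cite{HLWW} extends it to every fixed non-zero shift. We have taken the damping parameter to be $1/2$ and omitted the twist by $m^{iv}$.

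We also use the Bombieri--Vinogradov theorem and the fundamental lemma of the sieve (\cite[Chapters 17 and 6]{IK}). The latter has the following form. Suppose that for squarefree $d$ a finite sequence of integers has $Z\gamma(d)+R_d$ terms divisible by $d$, where $\gamma$ is multiplicative and $0\leq\gamma(\ell)\leq\min(1/2,2/\ell)$. Then for $2\leq z\leq U$ the number of its $z$-rough terms is
$$Z\prod_{\ell\leq z}(1-\gamma(\ell))\Bigl(1+O\Bigl(\exp\Bigl(-\frac{\log U}{\log z}\Bigr)\Bigr)\Bigr)+O\Bigl(\sum_{d\leq U}|R_d|\Bigr),$$
with absolute implied constants.

\begin{lem}\label{involution}
Let $M/\Q$ be a finite Galois extension with group $G$ and discriminant $d_M$. Let $\mathcal C\subseteq G$ be a union of conjugacy classes of elements of order $2$. If $x\geq4$ and $\log|d_M|+\#G\leq x^{1-B}$, then the number of unramified primes $p\in(x,2x]$ with Frobenius in $\mathcal C$ is
$$\ll\frac{\#\mathcal C}{\#G}\cdot\frac xL,$$
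with an absolute implied constant.
\end{lem}
\noindent\textit{Proof.}
We may assume that $\mathcal C$ is the class of one element $\sigma$. Let $N$ be the fixed field of $\sigma$. Fix a smooth function $\psi\geq0$ supported in $[1/2,3]$ and equal to $1$ on $[1,2]$, with Mellin transform $\tilde\psi$. The explicit formula reads
$$\sum_{\mathfrak a}\Lambda_N(\mathfrak a)\,\psi\Bigl(\frac{\mathrm N\mathfrak a}x\Bigr)=\tilde\psi(1)x-\sum_\rho\tilde\psi(\rho)x^\rho,$$
where $\rho$ runs over the zeros of $\zeta_N$. The trivial zeros contribute $O(\#G)$. There are $O(\log|d_M|+\#G\log(|T|+2))$ non-trivial zeros with imaginary part in $[T,T+1]$ (\cite[Chapter 5]{IK}), and $\tilde\psi$ decays rapidly in the critical strip. By Theorem~\ref{zerofree} the right side is $\ll x+x^B(\log|d_M|+\#G)\ll x$. So $N$ has $O(x/L)$ prime ideals with norm in $(x,2x]$.

If $p$ has Frobenius in $\mathcal C$, the primes of degree one of $N$ above $p$ correspond to the fixed points of $\sigma$ on $G/\langle\sigma\rangle$. Their number is half the order of the centralizer of $\sigma$, that is $\#G/(2\#\mathcal C)$. The bound follows.
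\hfill$\square$\newline

The next lemma is a case of Bashmakov's Kummer theory \cite{Bashmakov}. We include the proof because we need it uniformly in the curve.

\begin{lem}\label{kummer}
Let $E/\Q$ have complex multiplication, let $q>163$, and let $P\in E(\Q)\setminus qE(\Q)$. Then $\Gal(\bar\Q/\Q(E[q]))$ acts on $\{R:qR=P\}$ through the full group of translations $E[q]$.
\end{lem}
\noindent\textit{Proof.}
Let $\mathcal O$ be the endomorphism ring of $E$ over $\bar\Q$. It has class number one, so $q$ does not divide its discriminant. The order of $\Gamma=\Gal(\Q(E[q])/\Q)$ divides $2\,\#(\mathcal O/q\mathcal O)^\times$, which is prime to $q$. Hence $H^1(\Gamma,E[q])=0$. The Kummer class of $P$ is non-zero, so it restricts to a non-zero homomorphism $\Gal(\bar\Q/\Q(E[q]))\to E[q]$. Its image is stable under $\Gamma$, and $E[q]$ is irreducible by Mazur's theorem \cite{Mazur}.
\hfill$\square$

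\begin{prop}\label{tail}
There is an absolute constant $C_0$ with the following property. Let $E/\Q$ have complex multiplication by an order in $K$, and let $P\in E(\Q)$ have infinite order. Let $y\geq163$ be such that $P\notin qE(\Q)$ for every prime $q>y$. Then for large $x$ at most $C_0x/(yL)$ primes $p\in(x,2x]$ satisfy all of the following: $p$ is inert in $K$; $p+1$ has a prime factor $Q>x^{1-\delta}$; and $i_p(P)$ has a prime factor $q>y$.
\end{prop}
\noindent\textit{Proof.}
For large $x$ these primes are of good reduction. They are supersingular by Deuring's criterion, so $\#E(\Fp)=p+1=kQ$ with $k\leq3x^\delta$.

Suppose that $q=Q$. Then $(kP\bmod p)$ is zero, so $p$ divides the denominator of the $X$-coordinate of $kP$ on a fixed Weierstrass model. This denominator has logarithm $O_{E,P}(k^2)$. Summing over $k$, we find $O_{E,P}(x^{3\delta})=o(x/L)$ such primes.

Otherwise $q$ divides $k$, so $y<q\leq3x^\delta$. Fix such a $q$. Let $M$ be the field generated by all points $R$ with $qR=P$. Its Galois group $G$ acts faithfully by affine maps on the set of these points, which is a plane over $\mathbb F_q$. Let $\mathcal C$ consist of the elements of $G$ which have a fixed point and whose linear part has the eigenvalues $1$ and $-1$. These elements have order $2$.

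The Frobenius at $p$ has characteristic polynomial $T^2+p\equiv T^2-1\pmod q$ on $E[q]$. In particular the $q$-primary part of $E(\Fp)$ is cyclic. Since $q$ divides $i_p(P)$, we get $(P\bmod p)\in qE(\Fp)$. Reduction is a bijection from the points $R$ with $qR=P$ to the corresponding points modulo $p$. So the Frobenius fixes one of them, and it lies in $\mathcal C$.

By the Weil pairing, the proportion of elements of $G$ whose linear part has determinant $-1$ is $1/(q-1)$. By Lemma~\ref{kummer}, $G$ contains all translations. Thus among the elements with a given linear part with eigenvalues $\pm1$, the proportion having a fixed point is $1/q$. Therefore $\#\mathcal C/\#G\leq1/(q(q-1))$.

We have $\#G\leq q^6$, and $M$ is unramified outside $q$ and the primes of bad reduction. By \cite[Proposition 6]{Serre81},
$$\log|d_M|\leq\#G\Bigl(\log\#G+\sum_{\ell\mid d_M}\log\ell\Bigr)\ll_Eq^7\ll x^{7\delta}.$$
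Since $7\delta<1-B$, Lemma~\ref{involution} applies for large $x$, uniformly in $q$. It gives $O(x/(q^2L))$ primes, with an absolute constant. We conclude by summing over $q>y$.
\hfill$\square$

\section{The largest prime factor of $p+1$}\label{shifted}

A family of functions $F=F_x:\Z_{\geq1}\to[0,1]$ will be called \emph{invariant} if, for large $x$, we have $F(\ell h)=F(h)$ for all $h$ and all primes $\ell$ with $\exp(L^{0.1})\leq\ell\leq W$. We begin by removing the weight from Theorem~\ref{typeII}.

\begin{lem}\label{unweighted}
Let $F$ be invariant. Fix $\eta>0$, a positive integer $C$, and $\psi\in C^1[0,2]$ vanishing on $[0,\eta]$. Let $\beta_n$ be supported on the rough integers in $[x^\eta,2x]$, with $|\beta_n|\leq(\tau(n)L)^C$. Then
$$\sum_{x<mn\leq2x}\psi\Bigl(\frac{\log m}L\Bigr)\bigl(\vartheta(m)-r(m)\bigr)\beta_nF(mn+1)=o\Bigl(x+x\sum_n\frac{|\beta_n|}n\Bigr).$$
\end{lem}
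\noindent\textit{Proof.}
Call the sum $\Sigma$, and write $\Sigma_{\mathcal A}$ for the same sum with the extra factor $\mathcal W_{\mathcal A}(mn+1)$. Only the integers $n\leq2x^{1-\eta}$ contribute.

\medskip\noindent\emph{First step.}
There is an integer $s$, depending on $\eta$ and $C$, such that $\Sigma_{\mathcal A}\ll x/L$ for every fixed $\mathcal A$ with $s$ elements.

Indeed, the terms with $\tau(n)>L^{C_1}$ contribute
$$\ll xL^{1+C-C_1}\sum_{n\leq2x}\frac{\tau(n)^{C+1}}n\ll\frac xL$$
if $C_1$ is large in terms of $C$. So we may assume that $|\beta_n|\leq L^{C_2}$, with $C_2$ depending only on $C$. Split the range of $n$ into $O(L^{C_2+4})$ intervals $[H,H(1+L^{-C_2-3}))$. On each of them replace the condition $x<mn\leq2x$ by $x<mH\leq2x$. The total error is
$$\ll\sum_{n\leq2x^{1-\eta}}L^{C_2}\cdot L\cdot\frac xnL^{-C_2-3}\ll\frac xL.$$
Partial summation in $m$ removes the factor $\psi(\log m/L)\log m$, at the cost of a factor $O(L)$. Now apply Theorem~\ref{typeII} with $H_1=x/H$, $H_2=H$ and the parameters $\eta/2$, $C_2$, $A=C_2+6$.

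\medskip\noindent\emph{Second step.}
Let $n\leq2x^{1-\eta}$ be rough and let $w$ be $\vartheta$ or $r$. Choose $m\in(x/n,2x/n]$ at random, with probability proportional to $w(m)$. We claim that for finitely many fixed distinct $a$, the variables $\omega_a(mn+1)$ converge in law to independent Poisson variables of mean $\log2$, uniformly in $n$.

The sets $\mathcal P_a$ are disjoint for large $x$. So the mixed factorial moment of orders $(j_a)$ equals
$$\prod_aj_a!\ \sum_d\mathrm{Prob}(d\mid mn+1),$$
where $d$ runs over the squarefree products of $j_a$ primes from each $\mathcal P_a$. Every such $d$ is at most $\exp(O(L^{0.2}))$ and has only prime factors below $W$. It is therefore prime to $n$, and the condition $d\mid mn+1$ puts $m$ in one reduced class modulo $d$.

For $w=r$, the fundamental lemma shows that each reduced class has probability $(1+o(1))/\varphi(d)$, uniformly. For $w=\vartheta$, the Bombieri--Vinogradov theorem allows us to replace the probabilities by $1/\varphi(d)$ with total error $o(1)$. In both cases the moment tends to $\prod_a(\log2)^{j_a}$. This proves the claim.

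\medskip\noindent\emph{Third step.}
Fix pairwise disjoint sets $\mathcal A_1,\ldots,\mathcal A_J$ with $s$ elements each. By the second step, the bounded variables $\mathcal W_{\mathcal A_j}(mn+1)$ become independent in the limit, with a common mean $\mu>0$ depending only on $s$. Hence the mean value of
$$\Bigl|1-\frac1{J\mu}\sum_{j=1}^J\mathcal W_{\mathcal A_j}(mn+1)\Bigr|$$
is $O_s(J^{-1/2})+o(1)$. The sum of $w(m)$ over $(x/n,2x/n]$ is $O(x/n)$, so
$$\Bigl|\Sigma-\frac1{J\mu}\sum_{j=1}^J\Sigma_{\mathcal A_j}\Bigr|\ll_{s,\psi}\bigl(J^{-1/2}+o(1)\bigr)\,x\sum_n\frac{|\beta_n|}n.$$
Apply the first step, let $x$ tend to infinity, and then let $J$ tend to infinity.
\hfill$\square$

\begin{lem}\label{extraction}
Let $F$ be invariant and let $g$ be a constant. Suppose that for $z=W$, and for $z=x^\eta$ with any fixed $0<\eta<1/4$, we have
\begin{equation}\label{sifted}
\sum_{\substack{x<N\leq2x\\ N\ z\text{-rough}}}F(N+1)=xV(z)\Bigl(g+O\Bigl(\exp\Bigl(-\frac L{4\log z}\Bigr)\Bigr)+o(1)\Bigr),
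\end{equation}
where the $O$-constant does not depend on $\eta$. Then
$$\sum_{x<p\leq2x}F(p+1)=(g+o(1))\frac xL.$$
\end{lem}
\noindent\textit{Proof.}
\emph{First step.}
Let $k\geq1$ and $0\leq j\leq k$. Put $w_i=\vartheta$ for $i\leq j$ and $w_i=r$ for $i>j$. Define a positive measure $\nu_{k,j,x}$ on $[0,2]^k$ as follows: each tuple of positive integers with $x<n_1\cdots n_k\leq2x$ places the mass
$$\frac{w_1(n_1)\cdots w_k(n_k)\,F(n_1\cdots n_k+1)}{xL^{k-1}}$$
at the point with coordinates $t_i=\log n_i/L$.

For $w=\vartheta$ or $r$, fixed $\varepsilon>0$ and large $x$, we have with absolute constants
$$\sum_{n\leq x^\varepsilon}\frac{w(n)}n\ll\varepsilon L,\qquad\sum_{n\leq Z}w(n)\ll Z\quad(Z\geq x^\varepsilon).$$
For $w=r$ the first sum is at most $1/V(x^\varepsilon)$, and the second bound follows from the fundamental lemma. Sum first over the largest $n_i$, which exceeds $x^{1/k}$. We find that $\nu_{k,j,x}$ has total mass $O_k(1)$. For $\varepsilon<1/k$, we also find that it gives mass $O_k(\varepsilon)$ to the set where $\min t_i<\varepsilon$.

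It suffices to prove the lemma along a subsequence of any given sequence $x\to\infty$. So we may assume that every $\nu_{k,j,x}$ converges weakly to a measure $\nu_{k,j}$. This measure is supported on the simplex $\Delta_k=\{t_i\geq0,\ \sum t_i=1\}$ and gives no mass to the set where $\min t_i=0$. The measures $\nu_{1,0}$ and $\nu_{1,1}$ are point masses at $1$. The first has mass $g$, by \eqref{sifted} with $z=W$. The second has mass
$$g'=\lim\frac Lx\sum_{x<p\leq2x}F(p+1).$$
We must show that $g'=g$.

\medskip\noindent\emph{Second step.}
For $k\geq2$ the measure $\nu_{k,j}$ does not depend on $j$. To compare $\nu_{k,j}$ with $\nu_{k,j-1}$, it suffices to integrate products $\prod_i\psi_i(t_i)$ of $C^1$ functions vanishing near $0$. Apply Lemma~\ref{unweighted} with $m=n_j$, taking for $\beta$ the Dirichlet convolution of the other $k-1$ factors, restricted to $n\leq 2x$. The hypotheses hold and $\sum_n|\beta_n|/n\ll L^{k-1}$. So the two integrals agree.

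Write $\nu_k=\nu_{k,0}$ for $k\geq1$. These measures are symmetric in the coordinates.

\medskip\noindent\emph{Third step.}
For $k\geq2$ we have $\nu_k=g\,dt_1\cdots dt_{k-1}$ on $\Delta_k$. To see this, let $k\geq 1$ and apply to $n_1$ the identity
$$r(n)\log n=\sum_{\substack{dm=n\\ d\text{ rough}}}\Lambda(d)\,r(m).$$
In the limit we may replace $\Lambda(d)\mathbf 1_{d\text{ rough}}$ by $\vartheta(d)$. The primes $d\leq W$ are negligible by the first step. The proper prime powers only affect products $n_1\cdots n_k$ divisible by the square of a prime greater than $W$. There are $O(x/W)$ such integers up to $2x$, so by Cauchy--Schwarz and the moments of $\tau$ their mass is $O(L^{O_k(1)}W^{-1/2})$. By the second step we obtain, for every polynomial $\Psi$,
\begin{equation}\label{split}
\int t_1\Psi(t_1,\ldots,t_k)\,d\nu_k=\int\Psi(t_0+t_1,t_2,\ldots,t_k)\,d\nu_{k+1}(t_0,\ldots,t_k).
\end{equation}

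For non-negative integers $a_i$ put
$$I(a_1,\ldots,a_k)=\int\prod_{i=1}^k\frac{t_i^{a_i}}{a_i!}\,d\nu_k.$$
By the binomial theorem, \eqref{split} gives
$$I(a+1,a_2,\ldots,a_k)=\frac1{a+1}\sum_{b=0}^aI(b,a-b,a_2,\ldots,a_k).$$
Each term on the right has one more entry than the term on the left, and the sum of its entries is one less. By symmetry and induction on $\sum a_i$, we deduce that $I(a_1,\ldots,a_k)$ equals $I(0,\ldots,0)$ with $k+\sum a_i$ entries. So it depends only on $k+\sum a_i$. For $k=1$ we know that $I(a)=g/a!$. Hence
$$I(a_1,\ldots,a_k)=\frac g{(k-1+\sum a_i)!}.$$
By Dirichlet's integral, these are the moments of $g\,dt_1\cdots dt_{k-1}$ on $\Delta_k$. Moments determine a measure of compact support, so the assertion follows.

\medskip\noindent\emph{Fourth step.}
Fix $0<\eta<1/4$ and let $S_F$ be $L/x$ times the left side of \eqref{sifted} for $z=x^\eta$. The integers $N$ which are not squarefree contribute $o(1)$. Those with exactly $k$ distinct prime factors, where $k\leq2/\eta$, contribute
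$$\frac1{k!}\int_{\min t_i>\eta}\frac{d\nu_{k,k,x}}{t_1\cdots t_k}+o(1).$$
The hyperplanes $t_i=\eta$ have no mass in the limit. Thus
$$\lim S_F=g'+g\,b(\eta),\qquad b(\eta)=\sum_{k\geq2}\frac1{k!}\int_{\Delta_k\cap\{\min t_i>\eta\}}\frac{dt_1\cdots dt_{k-1}}{t_1\cdots t_k}.$$
The same reasoning applies to the constant function $1$. It satisfies \eqref{sifted} with $g=1$ by the fundamental lemma, and it has $g'=1$ by the prime number theorem. So $\lim S_1=1+b(\eta)$. Since $LV(x^\eta)\ll1/\eta$, formula \eqref{sifted} gives
$$g'-g=\lim(S_F-gS_1)\ll\frac1\eta\exp\Bigl(-\frac1{4\eta}\Bigr).$$
We conclude by letting $\eta$ tend to $0$.
\hfill$\square$\newline

Let $e$ be any even positive integer and let $y\geq e$. By Dirichlet's theorem, the primes $p$ such that the $y$-part of $p+1$ equals $e$ have density
$$\kappa(e,y)=\frac1e\prod_{\ell\leq y,\ \ell\nmid e}\frac{\ell-2}{\ell-1}\gg_e\frac1{\log y}.$$
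Let $\mathcal G(x;e,y)$ be the set of these primes which lie in $(x,2x]$ and for which $p+1$ has a prime factor greater than $x^{1-\delta}$.

\begin{prop}\label{supply}
For fixed $e$ and $y$ we have $\#\mathcal G(x;e,y)=\bigl(c\,\kappa(e,y)+o(1)\bigr)x/L$.
\end{prop}
\noindent\textit{Proof.}
Let $\mathcal K$ be the set of positive integers with $y$-part $e$. Let $F$ be the characteristic function of the elements of $\mathcal K$ having a prime factor greater than $x^{1-\delta}$. This family is invariant. By Lemma~\ref{extraction}, it suffices to verify \eqref{sifted} with $g=c\,\kappa(e,y)$.

An integer $N\in(x,2x]$ with $F(N+1)=1$ is uniquely of the form $kQ-1$, with $Q>x^{1-\delta}$ prime, $k\in\mathcal K$ and $k\leq3x^\delta$. For fixed $k$, the prime $Q$ runs over an interval contained in $[1,3x/k]$. Let $Z_k$ be the number of primes in it. Then $Z_k\ll x/(kL)$, and uniformly for $k\leq x^\delta$ we have
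$$Z_k=(1+o(1))\frac x{k\log(x/k)}.$$

If $d$ is not prime to $k$, it divides none of the numbers $kQ-1$. Otherwise it divides $Z_k/\varphi(d)+R_{k,d}$ of them, and the Bombieri--Vinogradov theorem gives $\sum_{d\leq x^{1/4}}|R_{k,d}|\ll x/(kL^{10})$. Since $k$ is even, the fundamental lemma applies. The number of $z$-rough values of $kQ-1$ is therefore
$$Z_k\prod_{\ell\leq z,\ \ell\nmid k}\Bigl(1-\frac1{\ell-1}\Bigr)\Bigl(1+O\Bigl(\exp\Bigl(-\frac L{4\log z}\Bigr)\Bigr)\Bigr)+O\Bigl(\frac x{kL^{10}}\Bigr).$$
The last terms have sum $o(xV(z))$. Since $z\geq W$ and $k$ has $O(L)$ prime factors, the product is uniformly $(1+o(1))V(z)\mathfrak S(k)$, where
$$\mathfrak S(k)=\prod_{\ell\mid k}\frac\ell{\ell-1}\ \prod_{\ell\nmid k}\Bigl(1-\frac1{(\ell-1)^2}\Bigr).$$

Write $k=ek'$, where $k'$ is $y$-rough. Then $\mathfrak S(k)=\mathfrak S(e)\prod_{\ell\mid k'}(1+1/(\ell-2))$. Expanding this product as a sum over the squarefree divisors of $k'$, we get
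$$\lim_{T\to\infty}\frac1T\sum_{k\in\mathcal K,\ k\leq T}\mathfrak S(k)=\frac{\mathfrak S(e)V(y)}e\prod_{\ell>y}\Bigl(1+\frac1{\ell(\ell-2)}\Bigr)=\kappa(e,y).$$
By partial summation,
$$\lim_{x\to\infty}\frac1x\sum_{k\in\mathcal K}\mathfrak S(k)Z_k=\kappa(e,y)\int_0^\delta\frac{dt}{1-t}=c\,\kappa(e,y).$$
This proves \eqref{sifted}.
\hfill$\square$

\section{The proof of the Main Theorem}

We prove a more precise statement, which we need again in the next section.

\begin{prop}\label{precise}
Let $E$, $K$ and $P_1,\ldots,P_n$ be as in the Main Theorem, and let $e$ be any even positive multiple of $D_K$. For every sufficiently large $y$, there is a set of primes $p$ of positive lower density such that $\#E(\Fp)=p+1$, the $y$-part of $p+1$ is $e$, and every $i_p(P_j)$ divides $e$.
\end{prop}
\noindent\textit{Proof.}
The group $E(\Q)$ is finitely generated and $\kappa(e,y)\gg_e1/\log y$. So every sufficiently large $y\geq\max(163,e)$ has the following two properties: no $P_j$ lies in $qE(\Q)$ for a prime $q>y$, and
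$$\frac{nC_0}y<\frac12\,c\,\kappa(e,y).$$
A prime $p\in\mathcal G(x;e,y)$ is congruent to $-1$ modulo $|D_K|$. The quadratic character of $K$ is odd, so $p$ is inert in $K$, and $\#E(\Fp)=p+1$ for large $x$. By Propositions~\ref{tail} and~\ref{supply}, for large $x$ at least $\frac12c\,\kappa(e,y)x/L$ of these primes are such that no $i_p(P_j)$ has a prime factor greater than $y$. For them each $i_p(P_j)$ divides the $y$-part of $p+1$, which is $e$.
\hfill$\square$\newline

\noindent\textit{Proof of the Main Theorem.}
Apply Proposition~\ref{precise} with $e=\lcm(2,|D_K|)$.
\hfill$\square$

\section{On the integer $e$ of the Main Theorem}

One cannot always replace $e$ by $1$. For $K=\Q(i)$ the value $e=4$ is optimal:

\begin{exa}
The point $R=(-4,6)$ on $Y^2=X^3-25X$ has infinite order. All points of order $2$ are rational, so $2E(\Fp)$ has index $4$ in $E(\Fp)$ for every $p>5$. Hence $4$ divides $i_p(2R)$.
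\end{exa}

To obtain primitive points we must exclude the prime factors of $e$ from the index. In Theorem~\ref{explicit} a congruence does this.\newline

\noindent\textit{Proof of Theorem~\ref{explicit}.}
Here $K=\Q(i)$. Apply Proposition~\ref{precise} with $e=4$ if $a=19$ and with $e=8$ if $a=7$. The resulting primes satisfy $3\nmid p+1$, and $v_2(p+1)$ is $2$ or $3$ respectively. So they are congruent to $a$ modulo $24$, with finitely many exceptions. It remains to show that $i_p(P)$ is odd.

Since $p\equiv3\pmod4$ and $D$ is a square modulo $p$, the polynomial $X^2+D$ has no root in $\Fp$. Hence the $2$-primary part of $E(\Fp)$ is cyclic. The double of a point $(X,Y)$ has first coordinate $\bigl((X^2-D)/2Y\bigr)^2$, and $u$ is not a square modulo $p$. So $(P\bmod p)\notin2E(\Fp)$, and $i_p(P)$ is odd.

For $D=-2$ and $P=(-1,1)$ take $a=19$. This point has infinite order because $2P$ has the non-integral first coordinate $9/4$.
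\hfill$\square$

\begin{lem}\label{cyclic}
Let $E$ be as in Theorem~\ref{generic}. There is an even positive multiple $e$ of $D_K$ with the following property. For every quadratic twist $E'$ of $E$, the group $E'(\Fp)$ is cyclic of order $p+1$ for all but finitely many primes $p$ such that $e\mid p+1$ and $\gcd(e,(p+1)/e)=1$.
\end{lem}
\noindent\textit{Proof.}
Whichever multiple $e$ of $D_K$ we choose, these primes are inert in $K$, so the order is $p+1$ for large $p$. If $E'[q]\subseteq E'(\Fp)$, then $q$ divides $p-1$ by the Weil pairing, and so $q=2$. Thus it suffices to ensure that $4\nmid p+1$, or that the discriminant $\Delta$ of $f$ is a non-square modulo $p$.

If $D_K$ is odd, take $e=2|D_K|$. Then $4\nmid p+1$. If $\Delta<0$, take $e=4|\Delta D_K|$. Then $p\equiv-1\pmod{4|\Delta|}$, so $\Delta$ is a non-square. If $K=\Q(i)$ and $\Delta=2^b\Delta'$ with $b$ and $\Delta'$ odd and positive, take $e=4\Delta'$. Then $p\equiv3\pmod8$ and $p\equiv-1\pmod{4\Delta'}$, so $2$ is a non-square and $\Delta'$ is a square.

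These cases suffice. Indeed, $D_K$ is even only for $j=1728$, $66^3$ and $8000$. For $j=1728$ we have $\Delta=-4D^3$. For $j=66^3$ we have $K=\Q(i)$, and the curve is a quadratic twist of $Y^2=X^3-11X-14$, whose cubic has discriminant $32$.
\hfill$\square$\newline

We use thin subsets of $\Q$ in the sense of \cite[Chapter 3]{SerreTopics}. A thin set contains $O(H)$ numbers of height at most $H$, and a thin subset of a number field meets $\Q$ in a thin set. For a given $e$, choose for each $t$ a point $R_t\in E_t(\bar\Q)$ with $eR_t=P_t$.

\begin{lem}\label{hilbert}
Let $M$ be a number field and let $e\geq1$. For all $t\in\Q$ outside a thin set, the point $R_t$ has degree $e^2$ over $M(E_t[e])$.
\end{lem}
\noindent\textit{Proof.}
Put $M'=M(E[e])$. The map $E\to\mathbb P^1$ sending $R$ to the $X$-coordinate of $eR$ has degree $2e^2$. By Hilbert's irreducibility theorem, for $t$ outside a thin set its fibre over $t$ is a single closed point of degree $2e^2$ over $M'$.

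The curves $E_t$ and $E$ are isomorphic over $M''=M'(\sqrt{f(t)})$, and the isomorphism takes $R_t$ into this fibre. So $R_t$ has degree at least $e^2$ over $M''$, and hence over the subfield $M(E_t[e])$. The degree is at most $e^2$ because $P_t$ is rational.
\hfill$\square$\newline

\noindent\textit{Proof of Theorem~\ref{generic}.}

\noindent\emph{First step.}
Call $t$ \emph{indivisible} if $f(t)\neq0$, the point $P_t$ has infinite order, and $P_t\notin qE_t(\Q)$ for every prime $q$. All but $O(H)$ numbers $t$ of height at most $H$ are indivisible.

To see this, identify the twists with $E$ over $\bar\Q$. By Northcott's theorem, only finitely many points with rational $X$-coordinate are torsion, and the others have canonical height bounded below by a positive constant. Suppose that $P_t$ has infinite order and $P_t=qR$ with $R\in E_t(\Q)$. The canonical height is quadratic, so $q\ll\sqrt{\log 2H}$ and the $X$-coordinate of $R$ has height $O(H^{1/4})$. These two data determine $t$. This leaves $O(H^{1/2}\sqrt{\log 2H})$ possibilities.

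Call $t$ \emph{bad} if it is indivisible and the primes for which $P_t$ is primitive have density zero. It suffices to prove that the bad numbers form a thin set. Suppose that they do not.

\medskip\noindent\emph{Second step.}
Take $e$ as in Lemma~\ref{cyclic} and put $\lambda=1-\varphi(e)/e<1$. Choose $n$, and then $y\geq\max(163,e)$, such that
$$\lambda^n<\frac c2,\qquad\frac{nC_0}y<\frac{c\kappa}4,\qquad\text{where }\kappa=\kappa(e,y).$$
Let $M_0$ be generated by the roots of unity of order $e\prod_{\ell\leq y}\ell$. The condition that $p+1$ have $y$-part $e$ depends only on the Frobenius of $p$ in $M_0$. It defines a subset $\Omega_0$ of $\Gal(\bar\Q/\Q)$ of Haar measure $\kappa$.

By Lemma~\ref{hilbert} we can successively choose bad numbers $t_1,\ldots,t_n$ such that the fields
$$M_j'=M_{j-1}(E_{t_j}[e]),\qquad M_j=M_j'(R_{t_j})$$
satisfy $[M_j:M_j']=e^2$. All these fields are Galois over $\Q$, and $\Gal(M_j/M_j')$ acts on $R_{t_j}$ through all translations by $E_{t_j}[e]$.

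\medskip\noindent\emph{Third step.}
Let $\Omega_j$ be the set of $\sigma\in\Omega_{j-1}$ such that $\sigma R_{t_j}-R_{t_j}$ does not generate
$$A_j(\sigma)=E_{t_j}[e]\big/(\sigma-1)E_{t_j}[e].$$
This set is stable under conjugation, and membership depends only on $\sigma|_{M_j}$. If $\sigma$ restricts on $M_j$ to a Frobenius at a large prime $p$, the Kummer isomorphism
$$E_{t_j}(\Fp)/eE_{t_j}(\Fp)\simeq A_j(\sigma)$$
sends $P_{t_j}$ to $\sigma R_{t_j}-R_{t_j}$. So this element is a generator exactly when $i_p(P_{t_j})$ is prime to $e$. By Chebotarev's theorem and Lemma~\ref{cyclic}, the group $A_j(\sigma)$ is cyclic of order $e$ for every $\sigma\in\Omega_0$.

Fix the restriction of $\sigma\in\Omega_{j-1}$ to $M_j'$. As $\sigma$ runs over its extensions to $M_j$, the point $\sigma R_{t_j}-R_{t_j}$ takes each value in $E_{t_j}[e]$ once. The proportion of non-generators of $A_j(\sigma)$ is $\lambda$. By induction, $\Omega_n$ has measure $\lambda^n\kappa$.

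\medskip\noindent\emph{Fourth step.}
Let $x$ be large and let $p\in\mathcal G(x;e,y)$. If the Frobenius of $p$ is not in $\Omega_n$, then some $i_p(P_{t_j})$ is prime to $e$. This index divides $p+1$, so it either equals $1$ or has a prime factor greater than $y$. The first alternative accounts for $o(x/L)$ primes, because the $t_j$ are bad. Proposition~\ref{tail} bounds the second, because the $t_j$ are indivisible. By Chebotarev's theorem,
$$\#\mathcal G(x;e,y)\leq\Bigl(\lambda^n\kappa+\frac{nC_0}y+o(1)\Bigr)\frac xL\leq\Bigl(\frac34c\kappa+o(1)\Bigr)\frac xL.$$
This contradicts Proposition~\ref{supply}.
\hfill$\square$

\begin{rem}
For a given point $P$, whether $i_p(P)$ is prime to $e$ depends on the Frobenius of $p$ in one fixed number field. Proposition~\ref{supply} prescribes only the valuations of $p+1$ at the small primes. This is the reason for the congruence hypothesis in Theorem~\ref{explicit} and for the exceptional set in Theorem~\ref{generic}, which our proof does not determine.
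\end{rem}

\end{document}
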